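\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}
\def\bbF{\mathbb{F}}
\def\bbQ{\mathbb{Q}}
\def\bbZ{\mathbb{Z}}
\def\calA{\mathcal{A}}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
\def\calL{\mathcal{L}}
\def\calO{\mathcal{O}}
\def\calQ{\mathcal{Q}}
\def\bff{\mathbf{f}}
\def\bfk{\mathbf{k}}
\def\bfv{\mathbf{v}}
\def\bfw{\mathbf{w}}
\def\rmH{\mathrm{H}}
\def\rmin{\mathrm{in}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Ker{\operatorname{Ker}}
\def\Fl{\operatorname{Fl}}
\def\Gr{\operatorname{Gr}}
\def\CH{\operatorname{CH}}
\def\tr{\operatorname{tr}}
\def\Mat{\mathrm{Mat}}
\def\oU{\overline{U}}

\title{Even quivers, parity sheaves and affine pavings}
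\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Lusztig sheaves of a connected quiver are even
complexes over every field if and only if the quiver is of Dynkin or
affine type. This gives a basis of the positive part of a quantum
affine algebra in terms of parity complexes. We also prove that all
quiver Grassmannians of an affine quiver have affine pavings, as
conjectured by Cerulli Irelli, Esposito, Franzen and Reineke.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

All varieties below are complex, reduced and quasi-projective. All
representations of quivers are complex and finite dimensional.

Fix a finite connected quiver $\Gamma$ without loops, with vertex set
$I$ and arrow set $H$. We call $\Gamma$ \emph{tame} if its graph is a
Dynkin or an affine diagram of type $ADE$, and \emph{wild} otherwise.
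Any orientation is allowed, including the cyclic one. For a
representation $M$ and a sequence $\bfv=(v^1,\dots,v^m)$ of dimension
vectors with $v^m=\dim M$, let $\Fl_\bfv(M)$ be the projective variety
of flags of subrepresentations
$$
U^1\subset\cdots\subset U^m=M,\qquad \dim U^r=v^r.
$$
For $m=2$ this is the quiver Grassmannian $\Gr_{v^1}(M)$.

We use the notation of \cite{M1}. Thus $E_V$ is the space of
representations on an $I$-graded space $V$ of dimension $\nu$, and
$G_V=\prod_iGL(V_i)$. The set $Y_\nu$ consists of the flag types $y$ in
which each step is concentrated at one vertex. The variety
$\widetilde F_y$ of pairs formed by $x\in E_V$ and an $x$-stable flag of
type $y$ is smooth. The projection $\pi_y\colon\widetilde F_y\to E_V$ is
proper, and its fibres are of the form $\Fl_\bfv(M)$. For a field $\bfk$
we put $\calL_y=\pi_{y*}\underline\bfk$. A complex is \emph{even} if it
and its Verdier dual have no odd cohomology sheaves. The quiver is
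$\bfk$-\emph{even} if all $\calL_y$ are even, i.e., if no fibre of any
$\pi_y$ has odd cohomology over $\bfk$. It is \emph{even} if this holds
for all fields.

For a Dynkin quiver, Maksimau \cite{M1} used parity sheaves to construct
a basis of Lusztig's integral form ${}_\calA\bff$ of the positive part
of the quantum group, where $\calA=\bbZ[q,q^{-1}]$. He obtained a
geometric bialgebra structure under the assumption that $\Gamma$ is
even, proved this assumption in type $A$, and conjectured it for all
Dynkin quivers. The conjecture is proved in \cite{M2}; see \cite{McN}
for an approach through KLR-algebras. Outside the Dynkin case, evenness
is known for the Kronecker quiver \cite{MM1}, and affine pavings are
known for nilpotent representations of cyclic quivers \cite{Sa,ES}. Zhou
\cite{Zh} gives affine pavings of $\Fl_\bfv(M)$ in Dynkin type, and for
indecomposable $M$ in types $\widetilde A$ and $\widetilde D$. In type
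$\widetilde E$ he reduces the indecomposable case to the quasi-simple
one. (Evenness of all affine quivers is attributed to \cite{Zh} in
\cite{MM2}, but the main theorem of \cite{Zh} has the restrictions just
listed. We do not use it.) For affine quivers and $\ell$-adic
coefficients, Wu and Xiao \cite{WX} prove pointwise purity of $\calL_y$
on certain strata, and they report an independent proof of pointwise
purity by Xu and Zhao. Such results do not control torsion.

In Section 3 we determine all even quivers. Following \cite{DLP}, we say
that a variety $X$ has \emph{property} (S) if its Borel--Moore homology
$\rmH_*(X,\bbZ)$ is free and the cycle map $\CH_*(X)\to\rmH_*(X,\bbZ)$
is bijective. In particular, $X$ then has no odd homology.

\begin{thm}\label{thm_even}
The following conditions are equivalent.
\begin{enumerate}
\item The quiver $\Gamma$ is tame.
\item The variety $\Fl_\bfv(M)$ has property {\rm(S)} for all $M$ and
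all $\bfv$.
\item The quiver $\Gamma$ is even.
\item The quiver $\Gamma$ is $\bfk$-even for some field $\bfk$.
\end{enumerate}
\end{thm}

The main point is that property (S) can be transported along reflection
functors. To see this we compare parity sheaves on spaces of matrices.

Let $\calQ_V$ be the category of finite direct sums of shifts of direct
factors of the $\calL_y$ in the equivariant derived category
$D_{G_V}(E_V,\bfk)$. Let $K(\calQ)$ be the sum of the split Grothendieck
groups of the categories $\calQ_V$. We get the following extension of
the main results of \cite{M1}.

\begin{thm}\label{thm_basis}
Let $\bfk$ be any field.
\begin{enumerate}
\item For every $\Gamma$, Lusztig's induction and restriction functors
make $K(\calQ)$ a twisted $\calA$-bialgebra isomorphic to
${}_\calA\bff$.
\item If $\Gamma$ is tame, every indecomposable object of $\calQ_V$ is a
shift of an even complex. Hence ${}_\calA\bff$ has an $\calA$-basis
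given by indecomposable parity complexes.
\end{enumerate}
\end{thm}

In affine type there are infinitely many orbits, and the classification
of parity sheaves in \cite{JMW} does not apply, see \cite{MM1}. So the
word ``parity'' in (2) refers only to stalks and costalks.

Section 4 is devoted to affine pavings. Cerulli Irelli, Esposito,
Franzen and Reineke \cite[Thm.~4, Cor.~5]{CEFR} paved $\Gr_v(M)$ when
$\Gamma$ is Dynkin, and when $\Gamma$ is affine and acyclic and $M$ is
indecomposable or has rigid regular part. See \cite{LW} for earlier
results in type $\widetilde D$. It is conjectured in the introduction of
\cite{CEFR} that no condition on $M$ is needed. We prove this.

\begin{thm}\label{thm_pav}
The variety $\Gr_v(M)$ has an affine paving for all $M$ and all $v$ if
and only if $\Gamma$ is tame.
\end{thm}

We do not know whether all the varieties $\Fl_\bfv(M)$ of an affine
quiver have affine pavings. For longer flags we obtain only property
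(S).

\section{Quiver flag varieties}

\subsection{Pavings and property (S)}
A \emph{stratification} of $X$ is a finite partition
$X=X_1\sqcup\dots\sqcup X_n$ such that each $X_1\cup\dots\cup X_r$ is
closed. It is an \emph{affine paving} if the strata are affine spaces.
The empty variety counts as paved.

We use the following facts from \cite[Sec.~1]{DLP}. If all strata have
property (S), then so does $X$. If $X$ has property (S), then so does
any vector bundle over $X$. The same two statements hold for affine
pavings, the second one by the Quillen--Suslin theorem. A paved variety
has property (S). By the universal coefficient theorem, a projective
variety with property (S) has no odd cohomology over any field.

\begin{lem}\label{lem_triang}
Let $\Lambda_n\colon\calE_n\to\calF_n$, $1\leqslant n\leqslant n_0$, be
surjective morphisms of vector bundles over an affine space $C$. Let
$P_n\colon\calE_1\oplus\dots\oplus\calE_{n-1}\to\calF_n$ be morphisms of
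varieties over $C$. Then the equations
$\Lambda_n(z_n)=P_n(z_1,\dots,z_{n-1})$ define an affine space in
$\bigoplus_n\calE_n$.
\end{lem}
\begin{proof}
Choose a splitting of each $\Lambda_n$ and solve the equations in order.
This identifies the variety of solutions with the vector bundle
$\bigoplus_n\Ker\Lambda_n$, which is trivial.
\end{proof}

\subsection{Direct sums}
Write $h'$ and $h''$ for the source and the target of $h\in H$. For
representations $M'$, $M''$ with structure maps $x'$, $x''$ put
$$
\Hom_I(M'',M')=\bigoplus_{i\in I}\Hom(M''_i,M'_i),\quad
\Hom_H(M'',M')=\bigoplus_{h\in H}\Hom(M''_{h'},M'_{h''}).
$$
The map $d\colon\Hom_I\to\Hom_H$, $\phi\mapsto x'\phi-\phi x''$, has
kernel $\Hom(M'',M')$ and cokernel $\Ext^1(M'',M')$. The next lemma is
from \cite{CEFR,M2}.

\begin{lem}\label{lem_sum}
If $\Ext^1(M'',M')=0$, then $\Fl_\bfv(M'\oplus M'')$ is stratified by
vector bundles over the varieties
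$\Fl_{\bfv'}(M')\times\Fl_{\bfv''}(M'')$ with $\bfv'+\bfv''=\bfv$.
\end{lem}
\begin{proof}
Stratify by the type of the induced flag $U'$ in $M'$, and let $U''$ be
the induced flag in $M''$. Let $\Hom_I^f$ and $\Hom_H^f$ consist of the
maps sending each step of $U''$ to the corresponding step of $U'$.
Taking graphs identifies a stratum with the kernel of the morphism of
vector bundles $\Hom_I/\Hom_I^f\to\Hom_H/\Hom_H^f$ induced by $d$. This
morphism is surjective because $d$ is.
\end{proof}

\subsection{Cyclic quivers}\label{subs_cyclic}
Fix $p\geqslant1$. A \emph{nilpotent pair} $(T,e)$ is a finite
dimensional space $T=\bigoplus_{k\in\bbZ/p}T_k$ with a nilpotent
endomorphism $e$ such that $e(T_k)\subset T_{k-1}$. Choose a basis of
$T$ formed by Jordan chains of homogeneous vectors, and number the
chains $1,\dots,N$. If $b$ lies in the $a$th chain and
$e^lb\ne0=e^{l+1}b$, we give it the weight
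$$
\omega(b)=Nl+a.
$$
These weights are pairwise distinct. We say that a linear map has
\emph{$\omega$-degree} $n$ if it \emph{lowers} the weights by $n$. Thus
$e$ has $\omega$-degree $N$.

\begin{lem}\label{lem_centr}
An endomorphism of $T$ of $\omega$-degree $\leqslant-N$ that commutes
with $e$ is zero.
\end{lem}
\begin{proof}
It preserves each $\Ker e^l$, and $\Ker e^l$ is spanned by the basis
vectors of weight $\leqslant Nl$. So it cannot raise a weight by $N$ or
more.
\end{proof}

Versions of the next statement are in \cite{Sa,ES}. The proof follows
the method of \cite{DLP,Ty}, and it is a model for Section 4.

\begin{prop}\label{prop_cyclic}
The variety of flags of $e$-stable $\bbZ/p$-graded subspaces of $T$ of a
given type has an affine paving.
\end{prop}
\begin{proof}
Let $W^\bullet$ be a coordinate flag of this type. For a basis vector
$b$ put $t(b)=\min\{r;\ b\in W^r\}$. Let $\mathfrak n^-$ and
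$\mathfrak n^+$ be spanned by the matrix units that strictly increase,
respectively decrease, $t$. The Schubert cell of $W^\bullet$ consists of
the flags $(1+\gamma)W^\bullet$, where $\gamma=\sum_{n>0}\gamma_n$ and
$\gamma_n\in\mathfrak n^-$ has $\bbZ/p$-degree $0$ and $\omega$-degree
$n$. Such a flag is $e$-stable if and only if the
$\mathfrak n^-$-component of $(1+\gamma)^{-1}e(1+\gamma)$ vanishes.

In $\omega$-degree $N$ this says that $e$ preserves $W^\bullet$. Assume
this, since otherwise there is no solution. In $\omega$-degree $N+n$ it
says that the $\mathfrak n^-$-component $[e,\gamma_n]^-$ of
$[e,\gamma_n]$ equals a polynomial in $\gamma_1,\dots,\gamma_{n-1}$. By
Lemma \ref{lem_triang} it suffices to show that
$\gamma_n\mapsto[e,\gamma_n]^-$ is onto the part of $\mathfrak n^-$ of
$\bbZ/p$-degree $-1$ and $\omega$-degree $N+n$.

The trace pairing identifies a linear form on this part with an element
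$f\in\mathfrak n^+$ of the opposite degrees. Suppose that the form
vanishes on the image. Then $\tr([f,e]\gamma_n)=0$ for all $\gamma_n$.
Since $e$ preserves $W^\bullet$, we have $[f,e]\in\mathfrak n^+$. Hence
$[f,e]=0$, and $f=0$ by Lemma \ref{lem_centr}.
\end{proof}

\begin{coro}\label{coro_cyclic}
If $\Gamma$ is an oriented cycle, every $\Fl_\bfv(M)$ has an affine
paving.
\end{coro}
\begin{proof}
Let $p$ be the length of the cycle and let $e$ be the sum of the arrows.
Every subrepresentation splits along the generalized eigenspaces of
$e^p$. The eigenvalue $0$ gives a nilpotent pair. On the summand with
eigenvalue $\lambda\ne0$ the arrows are invertible, so
subrepresentations correspond to subspaces at one vertex that are stable
under the nilpotent operator $e^p-\lambda$. Thus $\Fl_\bfv(M)$ is a
disjoint union of products of varieties from Proposition
\ref{prop_cyclic}.
\end{proof}

\subsection{Reminder on acyclic tame quivers}\label{subs_reminder}
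Let $\Gamma$ be tame and acyclic. We refer to \cite{BGP,DR,CB} for this
section. Let $S_i$ be the simple representation at $i$, let $\alpha_i$
be its dimension vector, and let $s_i$ be the simple reflection. For a
sink $i$ put $M_\rmin=\bigoplus_{h''=i}M_{h'}$. The reflection
$\sigma_iM$ is obtained by reversing the arrows at $i$ and replacing
$M_i$ by the kernel of $M_\rmin\to M_i$. This map is surjective if and
only if $S_i$ is not a direct factor of $M$, and then
$\dim\sigma_iM=s_i(\dim M)$. Reflecting once at each vertex, always at a
sink, gives the Coxeter functor $C$ and the Coxeter element $c$. A
representation is \emph{preprojective} if a power of $C$ kills it. In
Dynkin type all representations are preprojective.

Now let $\Gamma$ be affine. Let $\delta$ be the minimal positive
imaginary root and let $\partial(v)=\langle\delta,v\rangle$ be the
defect, where $\langle\,,\rangle$ is the Euler form.

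(A1) An indecomposable representation is preprojective, regular or
preinjective according as its defect is negative, zero or positive. If
$P$, $R$, $J$ are direct sums of indecomposables of these three kinds,
then
\begin{gather*}
\Hom(R,P)=\Hom(J,P)=\Hom(J,R)=0,\\
\Ext^1(P,R)=\Ext^1(P,J)=\Ext^1(R,J)=0.
\end{gather*}
In particular, a subrepresentation of $R$ has defect $\leqslant0$, with
equality only if it is regular. Duality exchanges preprojective and
preinjective representations.

(A2) The functor $\sigma_i$ kills $S_i$ and otherwise preserves the
three kinds. If $\partial'$ is the defect of the reflected quiver, then
$\partial'(s_iv)=\partial(v)$ and $\partial'(\alpha_i)=\delta_i>0$. The
vectors fixed by $c$ are the multiples of $\delta$. The dimension vector
of a regular representation has a finite $c$-orbit.

(A3) The regular representations form an exact abelian subcategory,
closed under extensions. It is a direct sum of \emph{tubes}, with no
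$\Hom$ and no $\Ext^1$ between different tubes. The simple objects of a
tube can be labelled $R_k$, $k\in\bbZ/p$, so that $\Ext^1(R_k,R_l)$ is
one-dimensional for $l=k-1$ and zero otherwise. We have
$\sum_k\dim R_k=\delta$.

\subsection{A model for a tube}\label{subs_tube}
Fix a tube. Choose $\eta_k\in\Hom_H(R_k,R_{k-1})$ with nonzero class in
$\Ext^1$. For $\zeta\colon T\to T'$ of $\bbZ/p$-degree $-1$ write
$\eta\otimes\zeta=\sum_k\eta_k\otimes\zeta|_{T_k}$. To a nilpotent pair
we attach the representation
$$
M(T,e)=\bigoplus_kR_k\otimes T_k,\qquad
x=\sum_kx_{R_k}\otimes1+\eta\otimes e.
$$

\begin{lem}\label{lem_tube}
The functor $(T,e)\mapsto M(T,e)$ is an exact equivalence from nilpotent
pairs to the tube. It induces isomorphisms on $\Ext^1$, given by
$\zeta\mapsto\eta\otimes\zeta$.
\end{lem}
\begin{proof}
For two pairs, $\Hom$ and $\Ext^1$ are the kernel and the cokernel of
$\psi\mapsto e'\psi-\psi e$, from maps of $\bbZ/p$-degree $0$ to maps of
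$\bbZ/p$-degree $-1$. The assignments $\psi\mapsto1\otimes\psi$ and
$\zeta\mapsto\eta\otimes\zeta$ define a morphism from this complex to
the complex $d\colon\Hom_I\to\Hom_H$. It is a quasi-isomorphism for
simple pairs by (A3), hence for all pairs by the five lemma. So the
functor is fully faithful, and its essential image is the closure of the
$R_k$ under extensions.
\end{proof}

\begin{coro}\label{coro_defect0}
If $M$ is regular and $\partial(v^r)=0$ for all $r$, then $\Fl_\bfv(M)$
has an affine paving.
\end{coro}
\begin{proof}
By (A1) all steps of such a flag are regular, so they split along the
tubes. By Lemma \ref{lem_tube}, the variety $\Fl_\bfv(M)$ is a finite
disjoint union of closed subvarieties, each of which is a product of
varieties from Proposition \ref{prop_cyclic}.
\end{proof}

\section{Even quivers}

\subsection{Parity sheaves on matrices}
Let $\phi\colon\calE\to\calF$ be a morphism of vector bundles of ranks
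$a$ and $b$ on a variety $B$. For an integer $\rho$ put
\begin{align*}
Z_\rho(\phi)&=\{(x,F);\ x\in B,\ \phi(\calE_x)\subset F\subset\calF_x,\
\dim F=\rho\},\\
Z'_\rho(\phi)&=\{(x,K);\ x\in B,\ K\subset\Ker\phi_x,\
\dim\calE_x/K=\rho\}.
\end{align*}
The Chow groups of such varieties are compared in \cite{Ji} under
conditions on the degeneracy loci. We need a weaker statement, but for
arbitrary $B$ and $\phi$.

\begin{lem}\label{lem_flip}
If $Z'_j(\phi)$ has property {\rm(S)} for all $j\leqslant\rho$, then
$Z_\rho(\phi)$ has property {\rm(S)}.
\end{lem}
\begin{proof}
\emph{Step 1.} First take the tautological map over
$\Mat=\Hom(\bbC^a,\bbC^b)$, with the action of $G=GL_a\times GL_b$. This
is the space $E_V$ of the quiver $A_2$. Its orbits are the sets
$\calO_j$ of matrices of rank $j\leqslant\min(a,b)$. They have connected
stabilizers and no odd equivariant cohomology. Hence, over any field
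$\bfk$, there is up to a shift at most one indecomposable equivariant
parity complex with support $\overline\calO_j$, see
\cite[Thm.~2.12]{JMW} and \cite[Sec.~3.1--3.2]{M1}.

The varieties $Z_\rho$ and $Z'_j$ are vector bundles over Grassmannians.
Their projections $\pi$ and $\pi'_j$ to $\Mat$ are proper, and the
nonempty fibres are Grassmannians. So $\pi_*\underline\bfk$ and
$\pi'_{j*}\underline\bfk$ are even. The map $\pi'_j$ has image
$\overline\calO_j$ and is an isomorphism over $\calO_j$. Thus the
indecomposable parity complex with support $\overline\calO_j$ occurs in
$\pi'_{j*}\underline\bfk$. The complex $\pi_*\underline\bfk$ is
supported in rank $\leqslant\rho$. Therefore it is a direct factor of a
finite sum of shifts of the $\pi'_{j*}\underline\bfk$ with
$j\leqslant\rho$.

\emph{Step 2.} Return to the general case. Tensoring $\calE$ and $\calF$
by the same line bundle changes nothing, so we may assume that both are
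generated by finitely many global sections. Then they are pulled back
from the universal quotient bundles $Q_1$, $Q_2$ on two Grassmannians
$G_1$, $G_2$. Let $Y$ be the total space of $\Hom(Q_1,Q_2)$ over
$G_1\times G_2$, with its tautological map $\Phi$. Then $\phi$ is the
pull-back of $\Phi$ along a morphism $B\to Y$. Put
$$
Z=Z_\rho(\Phi),\qquad Z'=\coprod_{j\leqslant\rho}Z'_j(\Phi).
$$
These varieties are smooth, and they are proper over $Y$.

Each $Z\times_YZ'_j(\Phi)$ is a vector bundle over a product of partial
flag varieties. Stratify $Z\times_YZ$ by the dimension of the
intersection of the two subspaces of $Q_2$. Each stratum is a vector
bundle over the product of $G_1$ and an orbit of a general linear group
on pairs of partial flags. By the Bruhat decomposition, $Z\times_YZ$ and
$Z\times_YZ'$ have affine pavings.

The variety $Y$ is the bundle with fibre $\Mat$ associated with a
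principal $G$-bundle on $G_1\times G_2$. So the conclusion of Step 1
holds for the direct images of $\underline\bfk_Z$ and
$\underline\bfk_{Z'}$ on $Y$. The graded morphism spaces between these
direct images are the Borel--Moore homology groups of the fibre
products, and composition is the convolution $\star$. This is
\cite[Sec.~8.6]{CG}, where the argument works over any field.

Consider the convolution ring $A=\rmH_*(Z\times_YZ,\bbZ)$, whose unit is
the class $[\Delta]$ of the diagonal. Let $A'\subset A$ be the two-sided
ideal spanned by the products $u\star u'$ with
$u\in\rmH_*(Z\times_YZ',\bbZ)$ and $u'\in\rmH_*(Z'\times_YZ,\bbZ)$.
Because of the pavings, all these groups commute with reduction modulo a
prime $\ell$. Step 1 with $\bfk=\bbF_\ell$ shows that $1=0$ in
$(A/A')\otimes\bbF_\ell$. This holds for every $\ell$, and $A$ is a
finitely generated abelian group, so $A=A'$. The cycle maps of the three
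fibre products are bijective and respect convolution. Hence there are
algebraic cycles $u_1,u'_1,\dots,u_n,u'_n$ such that
\begin{equation}\label{eq_diag}
[\Delta]=\sum_{l=1}^nu_l\star u'_l\quad\text{in }\CH_*(Z\times_YZ).
\end{equation}

\emph{Step 3.} A cycle $u$ on $Z\times_YZ'$ defines a map
$$
\CH_*(B\times_YZ')\to\CH_*(B\times_YZ),\qquad
\beta\mapsto\mathrm{pr}_*\,\Delta_{Z'}^!(u\times\beta).
$$
Here $\Delta_{Z'}^!$ is the refined Gysin map of the diagonal of the
smooth variety $Z'$, and $\mathrm{pr}$ is the proper projection from
$B\times_YZ\times_YZ'$. Cycles on the other fibre products act in the
same way. Convolution corresponds to composition, and $[\Delta]$ acts by
the identity \cite[Chap.~6]{Fu}. The same formulas define maps in
Borel--Moore homology, compatible with the cycle maps
\cite[Sec.~19.1--19.2]{Fu}.

By \eqref{eq_diag}, the cycle map of $Z_\rho(\phi)=B\times_YZ$ is a
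direct summand of the sum of $n$ copies of the cycle map of
$B\times_YZ'=\coprod_{j\leqslant\rho}Z'_j(\phi)$. The latter is a
bijection between free abelian groups. Hence so is the former.
\end{proof}

\subsection{Reflection functors}
The effect of reflection functors on quiver flag varieties was studied
by Wolf \cite{Wo}, who compared them stratum by stratum. Lemma
\ref{lem_flip} allows us to compare the whole varieties.

\begin{prop}\label{prop_refl}
Let $i$ be a sink, and assume that $\phi\colon M_\rmin\to M_i$ is
surjective. Suppose that $\Fl_\bfw(\sigma_iM)$ has property {\rm(S)} for
every $\bfw$ of the form
$$
w^r=s_i(v^r)+j_r\alpha_i,\qquad j_1,\dots,j_{m-1}\geqslant0,\quad j_m=0.
$$
Then $\Fl_\bfv(M)$ has property {\rm(S)}.
\end{prop}
\begin{proof}
We change the flag at the vertex $i$ one step at a time. For
$0\leqslant s\leqslant m-1$, let $X(j_1,\dots,j_s)$ be the variety of
the following data:
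\begin{itemize}
\item a flag $U^\bullet$ of subrepresentations of the restriction of $M$
to $\Gamma\setminus\{i\}$, with the dimensions prescribed by $\bfv$,
\item subspaces $K^1\subset\dots\subset K^s$ with
$K^r\subset U^r_\rmin\cap\Ker\phi$ and
$\dim U^r_\rmin/K^r=v^r_i-j_r$,
\item subspaces $F^{s+1}\subset\dots\subset F^m=M_i$ with
$\phi(U^r_\rmin)\subset F^r$ and $\dim F^r=v_i^r$.
\end{itemize}
For $s=0$ this is $\Fl_\bfv(M)$. For $s=m-1$ it is
$\Fl_\bfw(\sigma_iM)$, since $\dim K^r=s_i(v^r)_i+j_r$.

Let $1\leqslant s\leqslant m-1$. Let $B$ be the variety of the data
defining $X(j_1,\dots,j_{s-1})$, with $F^s$ omitted. On $B$ the map
$\phi$ induces a morphism of vector bundles
$\psi\colon U^s_\rmin/K^{s-1}\to F^{s+1}$, where $K^0=0$. We have
$$
X(j_1,\dots,j_{s-1})=Z_{v^s_i}(\psi),\qquad
X(j_1,\dots,j_s)=Z'_{v^s_i-j_s}(\psi).
$$
The claim follows from Lemma \ref{lem_flip} by descending induction on
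$s$.
\end{proof}

\subsection{Tame quivers}

\begin{lem}\label{lem_regular}
Let $\Gamma$ be affine and acyclic, and let $M$ be regular. Then every
$\Fl_\bfv(M)$ has property {\rm(S)}.
\end{lem}
\begin{proof}
Put $D(\bfv)=-\sum_r\partial(v^r)$. If $\Fl_\bfv(M)$ is nonempty, then
$\partial(v^r)\leqslant0$ for all $r$ by (A1), so $D(\bfv)\geqslant0$.
Suppose that the lemma fails. Among the counterexamples, for all acyclic
orientations of the graph, choose one with $D(\bfv)$ minimal.

Let $i$ be a sink. The representation $\sigma_iM$ is regular. By
Proposition \ref{prop_refl} there is a counterexample
$\Fl_\bfw(\sigma_iM)$ with $w^r=s_i(v^r)+j_r\alpha_i$ and
$j_r\geqslant0$. By (A2) we have $D(\bfw)=D(\bfv)-\delta_i\sum_rj_r$. So
all $j_r$ are zero, and we have a minimal counterexample again.

Iterating, we see that $\Fl_{c^n\bfv}(C^nM)$ is a counterexample for
every $n\geqslant0$. In particular it is nonempty. The vectors
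$\dim C^nM$ are bounded by (A2), so each $v^r$ has a finite $c$-orbit.
The sum of this orbit is fixed by $c$. Hence it is a multiple of
$\delta$ and has defect zero. As $c$ preserves the defect, we get
$\partial(v^r)=0$ for all $r$. This contradicts Corollary
\ref{coro_defect0}.
\end{proof}

\begin{prop}\label{prop_tame}
If $\Gamma$ is tame, then every $\Fl_\bfv(M)$ has property {\rm(S)}.
\end{prop}
\begin{proof}
By Corollary \ref{coro_cyclic} we may assume that $\Gamma$ is acyclic.
Call $M$ \emph{good} if all its flag varieties have property (S).
Passing to annihilators shows that $M$ is good if and only if its dual
is good.

We claim that $M$ is good if $\sigma_iM$ is good for a sink $i$. Write
$M=M'\oplus S_i^{\oplus n}$, where $S_i$ is not a direct factor of $M'$.
Then $\sigma_iM'=\sigma_iM$, so $M'$ is good by Proposition
\ref{prop_refl}. The representation $S_i^{\oplus n}$ is projective, and
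its flag varieties are ordinary partial flag varieties. By Lemma
\ref{lem_sum} and the Schubert decomposition, $\Fl_\bfv(M)$ is
stratified by vector bundles over flag varieties of $M'$. This proves
the claim.

In Dynkin type, repeated reflections reduce us to $M=0$. In affine type
they reduce us to the case where $M$ has no preprojective factor. After
dualizing, $M$ has no preinjective factor. Further reflections then make
$M$ regular, and Lemma \ref{lem_regular} applies.
\end{proof}

\subsection{Wild quivers}
Ringel \cite{Ri} proved that, for a connected wild acyclic quiver, every
projective variety is a quiver Grassmannian. We pass to a covering in
order to allow oriented cycles.

\begin{prop}\label{prop_wild}
If $\Gamma$ is wild, then some quiver Grassmannian of $\Gamma$, and some
fibre of a map $\pi_y$, have nonzero odd cohomology over every field.
\end{prop}
\begin{proof}
It is enough to find odd cohomology over $\bbQ$.

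Assume first that $\Gamma$ is acyclic. Choose $M$ and $v$ such that
$\Gr_v(M)$ is an elliptic curve. Number the vertices so that each arrow
goes from a larger to a smaller number. Then every representation of
dimension $u$ has a unique flag whose successive quotients have
dimensions $u_1\alpha_1,u_2\alpha_2,\dots$. Let $y$ be the concatenation
of these types for $u=v$ and $u=\dim M-v$, with the zero steps omitted.
The fibre of $\pi_y$ over $M$ is $\Gr_v(M)$.

Now assume that $\Gamma$ contains an oriented cycle, and choose one with
no repeated vertex. Since $\Gamma$ is connected and wild, some vertex of
the cycle has valence $\geqslant3$. Let $\widetilde\Gamma$ be the
acyclic quiver with vertices $I\times\bbZ$ and arrows
$(h',n)\to(h'',n+1)$. The cycle lifts to an infinite path with
infinitely many vertices of valence $\geqslant3$. So $\widetilde\Gamma$
has a finite connected full subquiver with at least three such vertices,
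and this subquiver is wild. Choose $\widetilde M$, $\tilde v$,
$\tilde y$ for it as above.

Forgetting the coordinate $n$ gives $M$, $v$, $y$ for $\Gamma$. Let
$t\in\bbC^*$ act on $\widetilde M_{(i,n)}$ by $t^n$. This rescales the
arrows of $M$, so $\bbC^*$ acts on $\Gr_v(M)$ and on the fibre of
$\pi_y$ over $M$. In both cases the elliptic curve is a connected
component of the fixed locus. For a projective $\bbC^*$-variety $X$, the
localization theorem gives
$\dim\rmH^{\rm odd}(X,\bbQ)\geqslant
\dim\rmH^{\rm odd}(X^{\bbC^*},\bbQ)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_even}]
The implication $(1)\Rightarrow(2)$ is Proposition \ref{prop_tame}. The
fibres of $\pi_y$ are projective varieties of the form $\Fl_\bfv(M)$, so
$(2)\Rightarrow(3)$. Clearly $(3)\Rightarrow(4)$. Finally,
$(4)\Rightarrow(1)$ is Proposition \ref{prop_wild}.
\end{proof}

\subsection{The bialgebra $K(\calQ)$}

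\begin{proof}[Proof of Theorem \ref{thm_basis}]
In \cite[Sec.~2]{M1} the Yoneda algebra of the Lusztig sheaves over
$\bfk$ is identified with the KLR-algebra, for any quiver without loops.
Together with the categorification theorem of \cite{KL}, this gives an
algebra isomorphism $K(\calQ)\to{}_\calA\bff$ which takes the class of
$\calL_y[\dim\widetilde F_y]$ to the monomial $\theta_y$ in divided
powers of the generators. The deduction in \cite{M1} does not use the
Dynkin hypothesis. In particular, the classes of the $\calL_y$ span
$K(\calQ)$.

Let us compute the restriction. The stratification of
\cite[Sec.~9.2]{Lu} shows that the unshifted restriction of $\calL_y$ is
an iterated extension of complexes
$\calL_{y_1}\boxtimes\calL_{y_2}[-2m_{y_1,y_2}]$. The pairs $(y_1,y_2)$
and the integers $m_{y_1,y_2}$ do not depend on $\bfk$. Up to an even
shift of degrees, the equivariant $\Ext$-groups between two such
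complexes are the equivariant Borel--Moore homology groups of a product
of two varieties of the form
$\widetilde F_{y'}\times_{E_V}\widetilde F_{y''}$. This product is
stratified by vector bundles over orbits of pairs of flags. The
stabilizers are extensions of products of general linear groups by
unipotent groups. Hence the odd $\Ext$-groups vanish, and all the
extensions split.

So restriction preserves $\calQ$, and it is given on the $\calL_y$ by
the same formula as in characteristic zero. There it corresponds to the
coproduct of ${}_\calA\bff$ by \cite[Thm.~13.2.11]{Lu}. This proves (1).
A direct factor of an even complex is even, so (2) follows from Theorem
\ref{thm_even} and the Krull--Schmidt property.
\end{proof}

\section{Affine pavings of quiver Grassmannians}

Until Section \ref{subs_end}, the quiver $\Gamma$ is affine and acyclic.
Fix a vertex $o$ with $\delta_o=1$. Deleting it leaves a Dynkin quiver.
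Fix a tube, and label its simple objects so that $(R_0)_o=\bbC$ and
$(R_k)_o=0$ for $k\ne0$. Let $M=M(T,e)$, so that $M_o=T_0$. We keep the
basis, the weights $\omega$ and the integer $N$ of Section
\ref{subs_cyclic}.

\begin{prop}\label{prop_tubepav}
Every quiver Grassmannian of $M$ has an affine paving.
\end{prop}

For the proof we first fix the Schubert cell of the subspace at $o$. We
then degenerate $M$ by a grading which depends on this cell.

\subsection{Schubert cells at the vertex $o$}

\begin{lem}\label{lem_base}
Let $L$ be a representation of $\Gamma$ and let $W\subset L_o$ be a
subspace. The variety $\{U\in\Gr_u(L);\ U_o=W\}$ has an affine paving.
\end{lem}
\begin{proof}
Let $L^-$ be the subrepresentation generated by $W$. Let $L^+$ be the
largest subrepresentation with $L^+_o\subset W$. Since $\Gamma$ is
acyclic, we have $L^-_o=W$. Thus $L^-\subset L^+$, and $U_o=W$ means
that $L^-\subset U\subset L^+$. So our variety is a quiver Grassmannian
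of $L^+/L^-$, which is a representation of the Dynkin quiver
$\Gamma\setminus\{o\}$. It is paved by \cite[Cor.~5]{CEFR}.
\end{proof}

Let $W\subset T_0$ be a coordinate subspace and let $W^c\subset T_0$ be
its coordinate complement. The Schubert cell of $W$ consists of the
subspaces $(1+\gamma)W$, where $\gamma=\sum_{n>0}\gamma_n$ and
$\gamma_n\in\Hom(W,W^c)$ has $\omega$-degree $n$. Extend $\gamma$ by
zero to $T$, so that $\gamma^2=0$. Put
$$
e_\gamma=(1-\gamma)e(1+\gamma)=e+[e,\gamma]-\gamma e\gamma.
$$
The map $1\otimes(1-\gamma)$ is an isomorphism $M\to M(T,e_\gamma)$.
Therefore the preimages of the Schubert cells under $U\mapsto U_o$
stratify $\Gr_v(M)$ by the varieties
$$
X_W=\{(\gamma,U);\ U\in\Gr_v(M(T,e_\gamma)),\ U_o=W\}.
$$
We fix $W$ and construct a paving of $X_W$.

\subsection{A second grading}\label{subs_second}
Decompose $T=\bigoplus_{a=0}^pT^{(a)}$, where
$$
T^{(0)}=W^c,\qquad T^{(a)}=T_a\ \ (0<a<p),\qquad T^{(p)}=W.
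$$
For a basis vector $b\in T^{(a)}$ put $\omega^\flat(b)=\omega(b)-Na$. As
before, a map has $\omega^\flat$-degree $n$ if it lowers these weights
by $n$.

Let $\zeta$ be an endomorphism of $T$ of $\bbZ/p$-degree $-1$. Its
component $T^{(a)}\to T^{(a')}$ can be nonzero only if
$a'-a+1\in\{0,p,2p\}$. If $\zeta$ has $\omega$-degree $N+n$, then this
component has $\omega^\flat$-degree $n+N(a'-a+1)$. Let $\zeta^\flat$ be
the sum of the components with $a'=a-1$. Applying this to the three
terms of $e_\gamma$, we get
\begin{equation}\label{eq_egamma}
e_\gamma=e^\flat+\sum_{n>0}
\bigl([e,\gamma_n]^\flat+P_n(\gamma_1,\dots,\gamma_{n-1})\bigr).
\end{equation}
Here $e^\flat$ has $\omega^\flat$-degree $0$, the $n$th summand has
$\omega^\flat$-degree $n$, and $P_n$ is a polynomial map.

The pair $(T,e^\flat)$ is nilpotent. Put $M^\flat=M(T,e^\flat)$. This
representation has the same underlying space as $M$, and it is the
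direct sum of its $\omega^\flat$-weight subrepresentations. From now on
``graded'' and a lower index $n$ on a space of maps refer to
$\omega^\flat$.

\subsection{Equations of the strata}
Filter the underlying space of $M$ by the sums of the weight spaces of
$\omega^\flat$-weight at most $l$, for $l\in\bbZ$. For
$(\gamma,U)\in X_W$ let $\oU$ be the associated graded subspace of $U$.
By \eqref{eq_egamma} it is a graded subrepresentation of $M^\flat$, and
$\oU_o=W$. By semicontinuity, fixing the graded dimension vector of
$\oU$ defines a stratification of $X_W$.

On a stratum, $(\gamma,U)\mapsto\oU$ is a morphism to the variety of
graded subrepresentations of $M^\flat$ with this graded dimension vector
and with $\oU_o=W$. That variety is a product, over the weights, of
varieties from Lemma \ref{lem_base}. So it has an affine paving. Let $C$
be one of its cells. It suffices to prove that the preimage of $C$ is an
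affine space.

Since $C$ is affine, the tautological bundle $\oU$ on $C$ has a graded
complement $\oU^c$. We identify it with $M^\flat/\oU$. The $I$-graded
subspaces $U$ with associated graded subspace $\oU$ are the graphs of
the maps
$$
\phi=\sum_{n>0}\phi_n,\qquad \phi_n\in\Hom_I(\oU,M^\flat/\oU)_n.
$$
The condition $U_o=W$ means that the $o$-component of $\phi$ is zero.
Write the structure map $x$ of $M(T,e_\gamma)$ in blocks with respect to
$\oU\oplus\oU^c$. The graph of $\phi$ is a subrepresentation if and only
if
$$
x_{21}+x_{22}\phi-\phi x_{11}-\phi x_{12}\phi=0.
$$
The component of degree $0$ of this equation holds because $\oU$ is a
subrepresentation of $M^\flat$, and there are no components of negative
degree. By \eqref{eq_egamma}, the component of degree $n>0$ says that
$$
\Lambda_n(\phi_n,\gamma_n):=d\phi_n+(\eta\otimes[e,\gamma_n]^\flat)_{21}
\ \in\ \Hom_H(\oU,M^\flat/\oU)_n
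$$
equals a polynomial in the $\phi_l$ and $\gamma_l$ with $l<n$, whose
coefficients are regular on $C$. By Lemma \ref{lem_triang}, Proposition
\ref{prop_tubepav} now follows from the next lemma.

\begin{lem}\label{lem_surj}
At each point of $C$ and for each $n>0$, the linear map $\Lambda_n$ is
surjective on the space of pairs $(\phi_n,\gamma_n)$ such that the
$o$-component of $\phi_n$ is zero.
\end{lem}
\begin{proof}
\emph{Step 1.} We may drop the condition on the $o$-component. Indeed,
let $\psi\in\Hom(W,W^c)_n$ and extend it by zero to $T$. The operator
$e^\flat$ kills $T^{(0)}$ and has no component with target $T^{(p)}$. So
$e^\flat\psi=\psi e^\flat=0$, and $1\otimes\psi$ is an endomorphism of
$M^\flat$. It induces a homomorphism $\oU\to M^\flat/\oU$, i.e., an
element of $\Ker d$, whose $o$-component is $\psi$. Thus the condition
does not change the image of $d$. It remains to show that the classes of
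the elements $\eta\otimes[e,\gamma_n]^\flat$ span
$\Ext^1(\oU,M^\flat/\oU)_n$.

\emph{Step 2.} By (A1), the representation $\oU$ has no preinjective
factor and $M^\flat/\oU$ has no preprojective factor. Let $U'$ be the
largest regular subrepresentation of $\oU$. Let $U''/\oU$ be the largest
preinjective subrepresentation of $M^\flat/\oU$. Then $\oU/U'$ is
preprojective and $M^\flat/U''$ is regular. So $U''$ is regular by (A3).
The vanishing of $\Ext^1$ in (A1), together with $\Ext^2=0$, shows that
the natural maps
$$
\Ext^1(\oU,M^\flat/\oU)\to\Ext^1(U',M^\flat/\oU)\to
\Ext^1(U',M^\flat/U'')
$$
are isomorphisms.

By Lemma \ref{lem_tube}, the subrepresentations $U'\subset U''$ come
from $e^\flat$-stable $\bbZ/p$-graded subspaces $T'\subset T''$ of $T$.
They are graded, because they are canonically attached to $\oU$. Looking
at the vertex $o$, we see that
$$
T'_0\subset W\subset T''_0.
$$
By the same lemma, the last $\Ext$-group is $\Ext^1(T',T/T'')$ in the
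category of nilpotent pairs. Hence a linear form on its part of degree
$n$ is given by $\zeta\mapsto\tr(f\zeta)$, where $f$ is an endomorphism
of $T$ of $\bbZ/p$-degree $1$ and $\omega^\flat$-degree $-n$ such that
$$
f(T'')=0,\qquad f(T)\subset T',\qquad [f,e^\flat]=0.
$$
Assume that $\tr(f[e,\gamma_n]^\flat)=0$ for all $\gamma_n$. We must
prove that $f=0$.

\emph{Step 3.} The map $f$ kills $W$, and $f(T)\cap T_0\subset W$. So
its only components are $T^{(a)}\to T^{(a+1)}$ with $0\leqslant a<p$. It
follows that $f$ has $\omega$-degree $-N-n$, and that
\begin{equation}\label{eq_trace}
0=\tr(f[e,\gamma_n]^\flat)=\tr(f[e,\gamma_n])=\tr([f,e]\gamma_n).
\end{equation}
The components $T^{(a)}\to T^{(a')}$ of $e-e^\flat$ satisfy
$a'\geqslant a+p-1$. So $(a,a')$ is $(0,p-1)$, $(0,p)$ or $(1,p)$.
Composing with $f$ on either side leaves only maps $T^{(0)}\to T^{(p)}$.
Thus $[f,e]=[f,e-e^\flat]$ is an element of $\Hom(W^c,W)$, and its
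$\omega$-degree is $-n$. Since $\gamma_n$ is an arbitrary element of
$\Hom(W,W^c)$ of $\omega$-degree $n$, equation \eqref{eq_trace} gives
$[f,e]=0$. Hence $f=0$ by Lemma \ref{lem_centr}.
\end{proof}

\subsection{The general case}\label{subs_end}

\begin{proof}[Proof of Theorem \ref{thm_pav}]
If $\Gamma$ is wild, some quiver Grassmannian has odd cohomology by
Proposition \ref{prop_wild}, so it has no affine paving. The Dynkin case
is \cite[Cor.~5]{CEFR}, and the oriented cycle is Corollary
\ref{coro_cyclic}.

Let $\Gamma$ be affine and acyclic. Write
$$
M=P\oplus M^1\oplus\dots\oplus M^l\oplus J,
$$
where $P$ is preprojective, $J$ is preinjective and the $M^r$ lie in
pairwise different tubes. By (A1) and (A3), we have $\Ext^1(M'',M')=0$
whenever the summand $M''$ stands to the left of the summand $M'$. The
quiver Grassmannians of $P$ and $J$ are paved by \cite[Cor.~5]{CEFR}.
Those of the $M^r$ are paved by Lemma \ref{lem_tube} and Proposition
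\ref{prop_tubepav}. Repeated application of Lemma \ref{lem_sum} gives an
affine paving of $\Gr_v(M)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGP} I. N. Bernstein, I. M. Gelfand, V. A. Ponomarev,
\emph{Coxeter functors and Gabriel's theorem}, Russian Math. Surveys 28
(1973).

\bibitem{CEFR} G. Cerulli Irelli, F. Esposito, H. Franzen, M. Reineke,
\emph{Cell decompositions and algebraicity of cohomology for quiver
Grassmannians}, Adv. Math. 379 (2021), arXiv:1804.07736.

\bibitem{CG} N. Chriss, V. Ginzburg, \emph{Representation theory and
complex geometry}, Birkh\"auser, 1997.

\bibitem{CB} W. Crawley-Boevey, \emph{Lectures on representations of
quivers}, lecture notes, 1992.

\bibitem{DLP} C. De Concini, G. Lusztig, C. Procesi, \emph{Homology of
the zero-set of a nilpotent vector field on a flag manifold}, J. Amer.
Math. Soc. 1 (1988).

\bibitem{DR} V. Dlab, C. M. Ringel, \emph{Indecomposable representations
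of graphs and algebras}, Mem. Amer. Math. Soc. 173 (1976).

\bibitem{ES} J. N. Eberhardt, C. Stroppel, \emph{Motivic Springer
theory}, arXiv:2109.00305.

\bibitem{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer,
1998.

\bibitem{Ji} Q. Jiang, \emph{On the Chow theory of Quot schemes of
locally free quotients}, preprint, 2020.

\bibitem{JMW} D. Juteau, C. Mautner, G. Williamson, \emph{Parity
sheaves}, J. Amer. Math. Soc. 27 (2014).

\bibitem{KL} M. Khovanov, A. Lauda, \emph{A diagrammatic approach to
categorification of quantum groups I, II}, Represent. Theory 13 (2009);
Trans. Amer. Math. Soc. 363 (2011).

\bibitem{LW} O. Lorscheid, T. Weist, \emph{Quiver Grassmannians of
extended Dynkin type $D$, Parts 1 and 2}, arXiv:1507.00392,
arXiv:1507.00395.

\bibitem{Lu} G. Lusztig, \emph{Introduction to quantum groups},
Birkh\"auser, 1993.

\bibitem{M1} R. Maksimau, \emph{Canonical basis, KLR-algebras and parity
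sheaves}, arXiv:1301.6261.

\bibitem{M2} R. Maksimau, \emph{Flag versions of quiver Grassmannians
for Dynkin quivers have no odd cohomology}, arXiv:1909.04907.

\bibitem{MM1} R. Maksimau, A. Minets, \emph{KLR and Schur algebras for
curves and semi-cuspidal representations}, arXiv:2010.01419.

\bibitem{MM2} R. Maksimau, A. Minets, \emph{Stratifying quiver Schur
algebras via ersatz parity sheaves}, arXiv:2504.17430.

\bibitem{McN} P. J. McNamara, \emph{Representation theory of geometric
extension algebras}, preprint, 2017.

\bibitem{Ri} C. M. Ringel, \emph{Quiver Grassmannians for wild acyclic
quivers}, Proc. Amer. Math. Soc. 146 (2018), arXiv:1703.08782.

\bibitem{Sa} J. Sauter, \emph{Cell decompositions of quiver flag
varieties for nilpotent representations of the oriented cycle},
preprint, 2015.

\bibitem{Ty} J. Tymoczko, \emph{Linear conditions imposed on flag
varieties}, Amer. J. Math. 128 (2006).

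\bibitem{Wo} S. Wolf, \emph{A geometric version of BGP reflection
functors}, arXiv:0908.4244.

\bibitem{WX} Y. Wu, J. Xiao, \emph{On Lusztig sheaves for tame quivers},
arXiv:2610.29750.

\bibitem{Zh} X. Zhou, \emph{Affine pavings of quiver flag varieties},
arXiv:2206.00444.

\end{thebibliography}

\end{document}
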